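\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Thm-no-nr}{Sandwich Theorem}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Qu}[Thm]{Question}
\theoremstyle{remark}
\newtheorem*{Not}{Notation}
\numberwithin{equation}{section}

\title[An elementary bound for Burnside numbers]{An elementary bound in the
restricted Burnside problem for prime exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a free pro-$p$ group of rank $d \ge 2$, so that $R(d,p) = F/F^p$ is
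the largest finite $d$-generator group of exponent~$p$. The upper bound of
Vaughan-Lee and Zelmanov for the order of $R(d,p)$ is a tower of exponentials
of height~$3^p$. We replace it by a tower of absolutely bounded height. Thus
$\lvert R(d,p) \rvert$ is bounded by an elementary recursive function of $d$
and $p$ together.

The result follows from a bound of the form $d^{E(n)}$, with $E$ elementary,
for the nilpotency class of $d$-generator $n$-Engel Lie algebras of
characteristic greater than $\max\{n,5\}$. The main tool is a rewriting theorem
that turns distant repetitions of a commutator into short commutators with a
repeated entry. We also give a short proof of Kostrikin's theorem on thick
sandwiches, in a form that is uniform in the characteristic.

Finally, we estimate the indices of the iterated $p$-power series of~$F$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

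This paper is about the size of finite groups of prime exponent. Let $p$ be a
prime and let $F$ be a free pro-$p$ group of finite rank $d \ge 2$. By theorems
of Kostrikin~\cite{Ko59} for $i=1$ and of Zelmanov~\cite{Ze90,Ze91} in general,
the closed subgroup $F^{p^i}$ generated by all $p^i$th powers is open. The
quotient $R(d,p^i) = F/F^{p^i}$ is the largest finite $d$-generator group of
exponent~$p^i$.

The orders of these groups, the \emph{Burnside numbers}, define the metric on
$F$ that underlies Hausdorff dimension in the sense of Barnea and
Shalev~\cite{BaSh97}. Garaialde Oca\~na, Garrido and Klopsch~\cite{GGK20}
computed the Hausdorff spectrum of $F$ for several other filtrations. They left
the $p$-power series aside, pointing to the lack of estimates for Burnside
numbers. Already for $i=1$ the gap between the known bounds is very large:
\begin{itemize}
\item Adian and Repin~\cite{AdRe88} showed that the nilpotency class of
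  $R(2,p)$ grows at least exponentially with~$p$;
\item Adian and Razborov~\cite{AdRa87} made Kostrikin's proof effective and
  obtained a primitive recursive upper bound;
\item Vaughan-Lee and Zelmanov~\cite{VZ93} bounded $\lvert R(d,p) \rvert$ by a
  tower $d^{d^{\cdot^{\cdot^{d}}}}$ of height~$3^p$;
\item the class of $R(d,p)$ is at most $6d$ for $p \le 5$, see~\cite{HNV90},
  and at most $51d^8$ for $p=7$, see~\cite{VL94}.
\end{itemize}
We refer to \cite{VZ99,GrVL03} for general exponents. There towers of unbounded
height cannot be avoided: Newman observed that $\lvert R(d,2^i) \rvert$ is at
least a tower of height~$i$; see~\cite{VZ99}. Our main result says that this
does not happen along the primes.

We write $\exp_0(x) = x$ and $\exp_{k+1}(x) = 2^{\exp_k(x)}$, and we put
\[
E(n) = \exp_5(c\, n^3),
\]
where $c$ is a sufficiently large absolute constant.

\begin{Thm}\label{thm:groups}
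For every prime $p$ and every $d \ge 2$, the group $R(d,p)$ has nilpotency
class at most $d^{E(p)}$ and order at most $\exp_2(d^{E(p)})$. In particular,
$\lvert R(2,p) \rvert \le \exp_8(c\, p^3)$.
\end{Thm}

The group-theoretic statement rests on one for Lie algebras. A Lie algebra is
\emph{$n$-Engel} if $(\mathrm{ad}\, x)^n = 0$ for all its elements~$x$.

\begin{Thm}\label{thm:Lie}
Let $n \ge 3$, and let $L$ be an $n$-Engel Lie algebra over a field of
characteristic $0$ or $p > \max\{n,5\}$. If $L$ is generated by $d \ge 2$
elements, then $L$ is nilpotent of class at most $d^{E(n)}$.
\end{Thm}

For fixed $n$ and $p$, a conjecture of Zelmanov predicts a bound that is linear
in~$d$; see \cite{VZ99} and the recent discussion in~\cite{dETr26}. We make no
attempt to optimise the dependence on~$d$. The point of the two theorems is that
the number of exponentials does not depend on $n$ or~$p$.

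One of the filtrations treated in~\cite{GGK20} is the \emph{iterated $p$-power
series}, given by $\Pi_0^*(F) = F$ and $\Pi_i^*(F) = \Pi_{i-1}^*(F)^p$.
Theorem~\ref{thm:groups} determines the tower height of its indices up to an
additive constant that is independent of~$p$.

\begin{Cor}\label{cor:iterated}
Let $p \ge 5$ and $i \ge 1$. Then
\[
\exp_{2i}(d) \le \lvert F : \Pi_i^*(F) \rvert \le \exp_{2i}\big(d^{2E(p)}\big).
\]
\end{Cor}

Our method needs the Engel index to be smaller than the characteristic. It does
not estimate $\lvert R(d,p^i) \rvert$ for $i \ge 2$, and it does not determine
the Hausdorff spectrum of $F$ for the $p$-power series.

\medskip

\noindent\textit{General Strategy and Organisation.}
Kostrikin's theory provides a series of ideals in an Engel Lie algebra whose
factors are visibly locally nilpotent. If one bounds the dimensions of the
factors one after the other, every step costs at least one exponential. We show
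how to pass down such a series at a polynomial cost per step.

The tool for this is Proposition~\ref{prop:rewrite}, proved in
Section~\ref{sec:rewrite}. It concerns a certain multilinear commutator
$w(z_1,\ldots,z_R)$. A product of adjoint operators that contains $w$
sufficiently often, however far apart the copies are, can be rewritten so that
each term contains a commutator \emph{in the $z_i$ alone} with a repeated entry.
The proof is inspired by Amitsur's staircase argument for nil rings with a
polynomial identity~\cite{Am51}. It is more involved, because our identity can
only be applied to Lie elements.

In Section~\ref{sec:sandwich} we treat Lie algebras spanned by
\emph{sandwiches}, that is, by elements $x$ with $(\mathrm{ad}\, x)^2 = 0$. We
use the following result of Kostrikin and Zelmanov, in its qualitative form
only.

\begin{Thm-no-nr}[\cite{ZeKo90}]
A Lie algebra of characteristic different from $2$ that is generated by finitely
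many sandwiches is nilpotent.
\end{Thm-no-nr}

In Section~\ref{sec:class} we construct a series of length $2^{O(n)}$ and prove
Theorem~\ref{thm:Lie}. Theorem~\ref{thm:groups} and
Corollary~\ref{cor:iterated} are deduced in Section~\ref{sec:groups}.

\section{Engel pairs and repeated commutators}\label{sec:rewrite}

In this section we prove the rewriting theorem. We fix $n \ge 3$ and a field of
characteristic $0$ or $p > n$.

\begin{Not}
Commutators are left-normed. For a Lie algebra $L$ we denote by $\Ad(L)$ the
unital associative algebra generated by the maps $u \mapsto [u,x]$, $x \in L$,
acting on the right. The map attached to $x$ is again written~$x$, so that
$[x,y] = xy-yx$ in $\Ad(L)$. Inside an associative algebra, $L^{\le j}$ is the
span of all products of at most $j$ elements of $L$, including the empty
product.
\end{Not}

\subsection{Rearranging products}

An \emph{Engel pair} $(A,L)$ consists of a unital associative algebra $A$ and a
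Lie subalgebra $L$ that generates $A$ and satisfies
\begin{equation}\label{equ:Engel}
\sum_{\pi \in \mathrm{Sym}(n)} x_{\pi(1)} \cdots x_{\pi(n)} = 0
\qquad \text{for all $x_1,\ldots,x_n \in L$.}
\end{equation}
By linearisation, every $n$-Engel Lie algebra $L$ gives an Engel pair in
$\Ad(L)$.

Consider a product $x_1 \cdots x_t$ of elements of~$L$. A \emph{rearrangement}
of it is obtained by permuting the factors. A \emph{regrouping} is a product of
Lie monomials in the $x_i$ in which, altogether, every index occurs exactly
once. Each regrouping expands into a linear combination of rearrangements.
Swapping two adjacent factors of a regrouping changes it by a regrouping with
fewer factors. If the indices are totally ordered in some way, a \emph{record}
of a rearrangement is a factor that is larger than all factors to its left.

Part~(1) of the next lemma is classical; see~\cite{Ko90}. Part~(2) is a variant
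of Razmyslov's argument with Lie-decomposable words~\cite{Ra94}.

\begin{Lem}\label{lem:basic}
Let $(A,L)$ be an Engel pair and $x_1,\ldots,x_t \in L$.
\begin{enumerate}[\rm (1)]
\item The product $x_1 \cdots x_t$ is a linear combination of regroupings with
  fewer than $n$ factors.
\item For any total order on the indices, $x_1 \cdots x_t$ is a linear
  combination of rearrangements with fewer than $n$ records.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Modulo regroupings with fewer than $n$ factors, the left-hand side
of~\eqref{equ:Engel} equals $n!\, x_1 \cdots x_n$. Now use induction on~$t$.

(2) Order the rearrangements lexicographically by the position of the largest
factor, then by the position of the second largest, and so on. A rearrangement
with at least $n$ records begins with $X_1 \cdots X_n$, where the segment $X_j$
ends in the $j$th record. Let $\ell_j$ be the right-normed commutator of the
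factors of~$X_j$. Then $\ell_j - X_j$ is a combination of rearrangements of
$X_j$ that do not end in the record.

Expand the relation $\sum_\pi \ell_{\pi(1)} \cdots \ell_{\pi(n)} = 0$. One term
is $X_1 \cdots X_n$. For any other term, let $j$ be maximal such that its $j$th
segment is not~$X_j$. Then the $j$th record is the largest factor that has
changed its position, and it has moved to the left. So our rearrangement is a
combination of smaller ones.
\end{proof}

Next suppose that some factors of a product are singled out and named
$a_1,b_1,\ldots,a_N,b_N$. The \emph{depth} of a set of factors is the number of
$a$'s in it minus the number of~$b$'s. The set is \emph{premature} if, for
some~$l$, it contains more factors $b_i$ with $i \ge l$ than factors $a_i$ with
$i \ge l$.

\begin{Lem}\label{lem:stair}
Let $(A,L)$ be an Engel pair, $j \ge 1$ and $N = (n+1)^{j-1}$. Suppose that
$a_1,b_1,\ldots,a_N,b_N$ occur in this order among the factors of a product of
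elements of~$L$. Then the product is a linear combination of rearrangements,
each of which has an initial segment that is premature or of depth at least~$j$.
\end{Lem}

\begin{proof}
The case $j=1$ is clear. To pass from $j$ to $j+1$, cut the product into $n+1$
consecutive blocks, each containing $(n+1)^{j-1}$ complete pairs $a_i,b_i$, and
apply the induction hypothesis to each block. A premature initial segment of a
block gives one of the whole product. So we need only consider a term in which
every block has an initial segment of depth exactly~$j$. Write this term as
\[
G_0\, G_1 \cdots G_n\, G_{n+1},
\]
where the boundary between $G_{t-1}$ and $G_t$ is the end of such a segment in
block~$t$. Then $G_0$ has depth~$j$. For $1 \le t \le n$ the part $G_t$ has
depth~$0$ and consists of factors from blocks $t$ and $t+1$. Moreover, $G_n$
contains an~$a$.

Rewrite each of $G_1,\ldots,G_n$ as a combination of regroupings whose Lie
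monomials are sorted by decreasing depth. If a monomial of positive depth
occurs, we obtain an initial segment of depth at least $j+1$. So assume that all
monomials have depth~$0$. Give a monomial in $G_t$ the label $t$ if it involves
some $a_i$ or $b_i$, and the label $0$ otherwise.

Apply Lemma~\ref{lem:basic}(2) to the product of all these monomials, for an
order that refines the labels. The label $n$ occurs and there are fewer than $n$
records. Hence in each resulting term some monomial $x$ of label $t \ge 2$ is
preceded only by $G_0$ and by monomials of label at most $t-2$. What precedes
$x$ has depth $j$, and its $a$'s and $b$'s come from blocks $1,\ldots,t-1$.
Those in $x$ come from blocks $t$ and $t+1$. Expand all monomials, and in each
term consider the first $a$ or $b$ contributed by~$x$. If it is an $a$, it ends
an initial segment of depth $j+1$. If it is a $b$, it ends a premature one.
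\end{proof}

\subsection{The rewriting theorem}

We use the following constants:
\begin{equation}\label{equ:constants}
\begin{gathered}
N = (n+1)^{n^2}, \qquad M = (4n^2)^N+1, \qquad \Lambda = (2N+1)^{12n^2N},\\
S = n\, 4^{n\Lambda}, \qquad Q = n^{nS+2}.
\end{gathered}
\end{equation}
Let $w^{(0)}$ be a single variable, and let $w^{(k+1)}$ be the commutator of $M$
copies of $w^{(k)}$ in disjoint sets of variables. We put $w = w^{(Q)}$. This is
a multilinear Lie monomial in $R = M^Q$ variables $z_1,\ldots,z_R$. A
\emph{repeat} is a Lie monomial in $z_1,\ldots,z_R$ in which some variable
occurs at least twice.

The \emph{free Engel pair} on a set of generators is the quotient of the free
associative algebra by all relations~\eqref{equ:Engel} in Lie elements. It is
graded by the degree in each generator.

\begin{Prop}\label{prop:rewrite}
Let $(A,L)$ be the free Engel pair on $z_1,\ldots,z_R,y_1,y_2,\ldots$. Then
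$(AwA)^S$ lies in the ideal of $A$ generated by the repeats.
\end{Prop}

\begin{proof}
Factor out the ideal generated by the repeats, keep the notation $(A,L)$, and
assume that $(AwA)^S \ne 0$. Let $B$ be the Lie subalgebra generated by
the~$z_i$.

\smallskip

\emph{Step 1: Patterns.}
Let $v$ be a Lie monomial in the~$z_i$. A \emph{$v$-configuration} is a product
\[
g_0\, x_1\, g_1\, x_2 \cdots x_s\, g_s \qquad \text{with $0 \le s \le nS$,}
\]
where the \emph{separators} $x_t$ lie in $L$, and each \emph{gap} $g_t$ is a
possibly empty product of elements of $B$ in which some number $e_t$ of factors
equal to $v$ are \emph{marked}. Its \emph{pattern} is $(e_0,\ldots,e_s)$. Let
$\Omega(v)$ be the set of patterns of non-zero $v$-configurations. By
Lemma~\ref{lem:basic}(1), a word in the $z_i$ that contains one variable $n$
times is zero. Hence all entries of such patterns are less than $n$, and
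$\lvert \Omega(v) \rvert < Q$.

If $v = [v_1,\ldots,v_M]$, then $\Omega(v) \subseteq \Omega(v_\alpha)$ for
each~$\alpha$, as one sees by expanding the marked factors. Start from $w$ and
pass to one of the $M$ constituents whenever this enlarges $\Omega$ strictly.
This can happen fewer than $Q$ times. So we arrive at
$v = [v_1,\ldots,v_M]$ with
\[
\Omega := \Omega(v) = \Omega(v_1) = \ldots = \Omega(v_M) \supseteq \Omega(w).
\]
By our assumption and Lemma~\ref{lem:basic}(1), the set $\Omega$ contains a
pattern with $\sum e_t = S$. It also contains the pattern~$(1)$.

\smallskip

\emph{Step 2: The slope.}
For $\sigma \ge 0$, let $\mu(\sigma)$ be the maximum of $\sum e_t - \sigma s$
over~$\Omega$. Call a pattern \emph{optimal} if it attains this maximum. We have
$\mu(\sigma) \ge 1$, $\mu(0) \ge S$ and $\mu(n) < n$. If some optimal pattern
has $s \le \Lambda\mu(\sigma)$, then
$\mu(\sigma + \frac{1}{2\Lambda}) \ge \mu(\sigma)/2$. Since
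$S = n\,2^{2n\Lambda}$, this cannot happen for all multiples $\sigma$ of
$\frac1{2\Lambda}$ in $[0,n)$. We fix $\sigma \in [0,n)$ such that every optimal
pattern has
\[
s > \Lambda \mu, \qquad \text{where $\mu = \mu(\sigma)$.}
\]
Then $\sigma > \frac{1}{2n}$, for otherwise $\mu \ge S/2$ and
$s \le nS \le \Lambda\mu$.

Give marked factors the weight $1$, separators the weight $-\sigma$, and all
other factors the weight~$0$. We claim:
\begin{itemize}
\item[$(\ast)$] In a non-zero $v$- or $v_\alpha$-configuration with optimal
  pattern, every run of consecutive factors has weight at least $-n^2$.
\end{itemize}
Indeed, a run of smaller weight contains more than $n$ separators. Replace it by
a regrouping with fewer than $n$ factors that keeps the product non-zero, and
declare these factors to be separators. This decreases $s$ and increases
$\sum e_t - \sigma s$, which is impossible.

\smallskip

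\emph{Step 3: The window.}
Put $\eta = \frac1{3N}$, so that $\eta < \sigma$. For a given pattern, position
$t$ has \emph{height} $h(t) = e_0 + \ldots + e_t - \sigma t$ and \emph{level}
$\lfloor h(t)/\eta \rfloor$. Among the optimal patterns choose one for which
\begin{equation}\label{equ:potential}
\sum_{t=0}^s (nS+2)^{\lfloor h(t)/\eta \rfloor}
\end{equation}
is maximal, and fix a non-zero $v$-configuration with this pattern.

By $(\ast)$ we have $h(t') \ge h(t) - n^2$ for $t \le t'$. Also $h(0) \ge 0$ and
$h(s) = \mu$. Put $q = \lfloor s/\Lambda \rfloor \ge \max\{1,\mu/2\}$. As
$h(q\Lambda) - h(0) \le \mu + n^2$, there is $i<q$ with
$h((i+1)\Lambda) - h(i\Lambda) \le 2+n^2$. Between these two positions the
heights lie in an interval of length $3n^2+2$, so at most $12n^2N$ levels occur.

A sequence of length at least $(2N+1)^H$ that takes at most $H$ values has a
segment whose maximum is attained $2N+1$ times. This follows by induction on $H$:
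if the overall maximum is attained at most $2N$ times, cut the sequence at these
places and take the longest piece. Hence there are positions
$t_0 < t_1 < \ldots < t_{2N}$ of a common level $\ell$ such that no position
between them has larger level. For $i \ge 1$ the gap $g_{t_i}$ contains a marked
factor, since otherwise $h(t_i-1) = h(t_i) + \sigma$ would have larger level.

The \emph{window} is the part of the configuration from $x_{t_0+1}$ to the end
of~$g_{t_{2N}}$. In each of $g_{t_1},\ldots,g_{t_{2N}}$ expand the last marked
factor $v$ into words in $v_1,\ldots,v_M$, and keep one non-zero term. For
$1 \le \alpha \le M$ define an additive weight $\wt_\alpha$ on the factors of the
window. It is $-\sigma$ on separators, $1$ on the remaining marked factors $v$
and on the new factors $v_\alpha$, and $0$ on all others. Any two of these
weights differ by an integer-valued function.

Call a regrouping of the window \emph{live} if the whole product stays non-zero
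when the window is replaced by it. We claim that each initial segment $P$ of a
live regrouping satisfies
\begin{equation}\label{equ:walls}
-n^2 \le \wt_\alpha(P) < (\ell+1)\eta - h(t_0) \qquad \text{for all $\alpha$.}
\end{equation}
To see this, expand the Lie monomials and all marked factors $v$, and keep a
non-zero term. It is a $v_\alpha$-configuration, in which we mark the factors
$v_\alpha$ that stem from marked factors~$v$. It has the same $s$ and the same
$\sum e_t$ as before, so its pattern is optimal, and $(\ast)$ gives the lower
bound. Its heights agree with the old ones outside $[t_0,t_{2N}]$. If the upper
bound failed, some position inside this interval would have level larger
than~$\ell$. This would increase~\eqref{equ:potential}.

\smallskip

\emph{Step 4: The staircase.}
Each word in the expansion of $[v_1,\ldots,v_M]$ has decreasing indices to the
left of $v_1$ and increasing indices to the right. Sort the indices $2,\ldots,M$
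according to the sides on which they occur in our $2N$ words. We obtain a set
$C$ of at least $n^{2N}$ indices that occur monotonically in each word. In at
least $N$ words the direction is the same. Rename the positions of $N$ such
words $t_1 < \ldots < t_N$, and order $C$ by occurrence in these words.

Put $C_{N+1} = C$ and let $\gamma = \alpha_{N+1}$ be its first element. Write
$\delta_\alpha = \wt_\alpha - \wt_\gamma$. For $i = N,N-1,\ldots,1$ we now regroup
the part of the window from $x_{t_{i-1}+1}$ to the end of $g_{t_i}$. At the same
time we define a set $C_i \subseteq C_{i+1} \smallsetminus \{\alpha_{i+1}\}$ with
$\lvert C_i \rvert \ge n^{2i-2}$ and with first element~$\alpha_i$.

Write the part as $X_iZ_i$, where $X_i$ ends with the factor $v_{\alpha_{i+1}}$
of the word in~$g_{t_i}$. For $\alpha \in C$, the number
$\varepsilon_\alpha = \wt_\alpha(Z_i)$ is $1$ if $\alpha$ comes after
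$\alpha_{i+1}$, and $0$ otherwise. In particular $\varepsilon_\gamma = 0$.
Replace $Z_i$ by a regrouping with fewer than $n$ factors, keeping the window
live. Then do the same for $X_i$, using as few factors as possible. By
minimality, permuting the factors of $X_i$ does not change the whole product.
As $h(t_{i-1}) \ge \ell\eta$, the upper bound in~\eqref{equ:walls} shows that
every set $P$ of factors of $X_i$ has $\wt_\alpha(P) < \eta$. On the other hand,
\[
\wt_\alpha(X_i) = h(t_i)-h(t_{i-1}) - \varepsilon_\alpha > -\eta - \varepsilon_\alpha.
\]
Passing to complements, we get
\begin{equation}\label{equ:small}
-2\eta - \varepsilon_\alpha < \wt_\alpha(P) < \eta .
\end{equation}
So the integer $\delta_\alpha$ is at most $0$ on every factor of $X_i$, and these
values add up to $-\varepsilon_\alpha$. On the factors of $Z_i$ the weight
$\wt_\gamma$ vanishes, and the values of $\delta_\alpha$ are non-negative with
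sum~$\varepsilon_\alpha$.

Thus $\delta_\alpha$ vanishes on all factors of $X_iZ_i$ if
$\varepsilon_\alpha=0$. If $\varepsilon_\alpha = 1$, it is $-1$ on one factor of
$X_i$, it is $1$ on one factor of $Z_i$, and it vanishes on the others. There
are at most $(n-1)^2$ such pairs of factors. Let $(a_i,b_i)$ be the pair that
belongs to the largest number of
$\alpha \in C_{i+1} \smallsetminus \{\alpha_{i+1}\}$, and let $C_i$ be the set of
these~$\alpha$. Then
$\lvert C_i \rvert \ge (n^{2i}-1)/(n-1)^2 \ge n^{2i-2}$, as required.

\smallskip

\emph{Step 5: The contradiction.}
For $l \le i$ we have $\alpha_l \in C_i$, while for $l>i$ the index $\alpha_l$
does not come after~$\alpha_{i+1}$. Therefore every set $P$ of factors of
$X_1Z_1 \cdots X_NZ_N$ satisfies, for $1 \le l \le N$,
\[
\wt_{\alpha_l}(P) = \wt_\gamma(P) + \lvert \{ i \ge l \mid b_i \in P \} \rvert
- \lvert \{ i \ge l \mid a_i \in P \} \rvert .
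\]
By~\eqref{equ:small} we have $-\frac23 < \wt_\gamma(P) < \frac13$. If $P$ is
premature, then $\wt_{\alpha_l}(P) > \frac13 \ge \eta$ for some~$l$. If $P$ has
depth at least $n^2+1$, then $\wt_{\alpha_1}(P) < -n^2$. In both cases
\eqref{equ:walls} shows that $P$ is not an initial segment of a live regrouping.
By Lemma~\ref{lem:stair}, with $j = n^2+1$, the whole product is zero. This is a
contradiction.
\end{proof}

\section{Lie algebras spanned by sandwiches}\label{sec:sandwich}

The passage from sandwiches to thick sandwiches, in characteristic $p>5$, is due
to Kostrikin~\cite{Ko79,Ko90}. We need it to take a number of steps that does
not depend on~$p$. In this section we derive such a version from the Sandwich
Theorem. The ground field has characteristic $0$ or $p>5$, and no Engel
condition is assumed.

\subsection{Thickness}

An element $c$ of a Lie algebra $L$ is \emph{$j$-thick} if $cL^{\le j-1}c = 0$ in
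$\Ad(L)$. Equivalently, $[c,Y,c]=0$ for all sequences $Y$ of at most $j$
elements of~$L$. Here $[c,Y]$ stands for $[c,y_1,\ldots,y_i]$ if
$Y = (y_1,\ldots,y_i)$. Expanding $[y,c,c]=0$ in $\Ad(L)$ shows that a sandwich
$c$ satisfies $cLc=0$, so it is $2$-thick. We call $3$-thick elements
\emph{thick}.

\begin{Lem}\label{lem:closure}
Let $s$ be a sandwich and $K$ an ideal of~$L$. Let $\Phi(h,x;y_1,\ldots,y_r)$ be
a Lie monomial of degree at most $4$ in~$h$. Suppose that $h,x \in L$ are such
that $[x,s]=0$ and $\Phi$ vanishes for all $y_i \in K$. Then the same holds with
$[h,s]$ in place of~$h$. In particular, if $h \in K$ is $j$-thick in $K$, then
so is $[h,s]$.
\end{Lem}

\begin{proof}
For each scalar $\lambda$, the map $1+\lambda s$ is an automorphism of $L$ that
preserves $K$ and fixes~$x$. So the hypothesis holds for $h+\lambda[h,s]$. Take
the leading coefficient in~$\lambda$.
\end{proof}

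In particular, commutators of sandwiches are sandwiches.

\begin{Lem}\label{lem:thick}
Let $L$ be a Lie algebra.
\begin{enumerate}[\rm (1)]
\item Thick elements are $4$-thick.
\item If $c,c'$ are $j$-thick and $j \ge 4$, then $[c,c']$ is $(j+1)$-thick.
\item If $c_1,\ldots,c_{13}$ are pairwise commuting sandwiches and $a \in L$,
  then $[a,c_1,\ldots,c_{13}]$ is thick.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) If $c$ is thick, then $cy_1y_2y_3c$ is symmetric in the $y_i$, and expanding
$[c,y_1,y_2,y_3,c]=0$ gives $2cy_1y_2y_3c=0$.

(2) Put $b = [c,c']$. In a product $by_1 \cdots y_ib$ with $i \le j$, move the
second $b$ to the left. We see that it suffices to prove $b\,[b,Y]=0$ for
$\lvert Y \rvert \le j$. Now $[b,Y]$ is a sum of terms $[u,u']$ with $u=[c,Y_1]$,
$u' = [c',Y_2]$ and $\lvert Y_1 \rvert + \lvert Y_2 \rvert \le j$. If
$\lvert Y_1 \rvert \le j-2$, then each word in $bu$ has at most $j-1$ factors
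between its two~$c$'s. Otherwise $\lvert Y_2 \rvert \le 1$, and if we leave $u$
unexpanded, each word in $buu'$ has at most $3$ factors between its two~$c'$'s.
So $buu'=0$, and $bu'u=0$ by symmetry.

(3) First we show that a product $\tau$ of $k$ commuting sandwiches satisfies
$\tau L^{\le k}\tau=0$. This holds for $k=1$. Let $s$ be a sandwich that commutes
with~$\tau$. Since $s^2 = sLs = 0$, moving the second $s$ to the left gives
$sL^{\le k+1}s \subseteq sL^{\le k}$. Hence
$\tau s L^{\le k+1} s\tau \subseteq s\tau L^{\le k}\tau = 0$.

In $\Ad(L)$ the element $z=[a,c_1,\ldots,c_{13}]$ is a signed sum of words in
which each $c_i$ stands either to the left or to the right of~$a$. So in a word
of $zyy'z$ there are four ways to place the two copies of~$c_i$, and some four of
the $c_i$ are placed alike. Let $\tau$ be their product. Between the two copies
of $\tau$ there are at most four of the factors $a,y,y',a$, and some other~$c_i$.
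The latter commute with $\tau$ and can be moved out to the left, which only
replaces the remaining factors by commutators. So the word vanishes. The same
argument applies to $zz$ and $zyz$.
\end{proof}

\subsection{Existence of thick sandwiches}

A \emph{sandwich system} is a pair $(L,\cC)$, where $\cC$ is a set of sandwiches
that spans $L$ and is closed under commutators. We call it \emph{thin} if $\cC$
contains no non-zero thick element. A subset $\cC' \subseteq \cC$ is
\emph{normal} if $[c',c] \in \cC'$ for all $c' \in \cC'$ and $c \in \cC$. It then
spans an ideal.

\begin{Lem}\label{lem:ideal}
Let $(L,\cC)$ be thin and let $\cC'$ be a normal subset with span $K \ne 0$. Then
$K$ is not soluble, and $(K,\cC')$ is thin.
\end{Lem}

\begin{proof}
If $K$ were soluble, the last non-zero term of its derived series would be an
abelian ideal of $L$ spanned by elements of~$\cC$. These elements would be thick.

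Let $\mathcal D_j$ be the set of elements of $\cC'$ that are $j$-thick in~$K$. It
is normal in $\cC$ by Lemma~\ref{lem:closure}. Let $b=[h_1,h_2,h_3,h_4]$ with
$h_i \in \mathcal D_6$, and let $Y$ be a triple in~$L$. By the Leibniz rule,
$[b,Y]$ is a sum of commutators in each of which some $h_i$ is unchanged. Both
such a commutator and $b$ have the form $\pm[h_i,Y']$, with $Y'$ a sequence of at
most three elements of~$K$. They commute, because $h_i$ is $6$-thick in~$K$.
Hence $[b,Y,b]=0$, so $b$ is thick in $L$, and $b=0$. By
Lemma~\ref{lem:thick}, the span of $\mathcal D_3$ is therefore soluble. By the
first part it is zero.
\end{proof}

We shall use the familiar filtration attached to a subalgebra. Let $K$ be a Lie
algebra that maps to an associative algebra $A$, and let $\tau \in A$. Put
\[
K_0(\tau) = \{ u \in K \mid \tau u = 0 \}, \qquad
K_{i+1}(\tau) = \{ u \in K_i(\tau) \mid [u,K] \subseteq K_i(\tau) \}.
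\]
Straightforward inductions give
\begin{equation}\label{equ:filtration}
[K_i(\tau),K_j(\tau)] \subseteq K_{i+j}(\tau) \qquad \text{and} \qquad
\tau\, K^{\le i}\, K_i(\tau) = 0 .
\end{equation}
If $\tau u = \tau K u = 0$, then $u \in K_1(\tau)$. All of this has a mirror
image, with $\tau$ on the right.

\begin{Prop}\label{prop:thick}
If $(L,\cC)$ is a thin sandwich system, then $L=0$.
\end{Prop}

\begin{proof}
Assume that $L \ne 0$. Central elements are thick, so no non-zero element of
$\cC$ vanishes in $\Ad(L)$. By Zorn's Lemma, $\Ad(L)$ has a quotient $A$ with the
same property, in which every non-zero ideal contains a non-zero element
of~$\cC$.

By Lemma~\ref{lem:thick}(3), any product of $13$ pairwise commuting elements of
$\cC$ is zero in $\Ad(L)$. Let $t \in A$ be a non-zero product of as many pairwise
commuting elements of $\cC$ as possible. Let $\cC'$ be the set of elements of
$\cC$ that map into $AtA$. It is normal and spans an ideal $K \ne 0$. By
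Lemma~\ref{lem:ideal}, the system $(K,\cC')$ is thin. If $x \in \cC$ commutes
with the factors of $t$, then $tx=0$. Consequently:
\begin{itemize}
\item[$(\dagger)$] Every finite set $\Sigma' \subseteq \cC'$ lies in a finite set
  $\Sigma \subseteq \cC$ such that $x\Sigma' = \Sigma' x = 0$ in $A$ for all
  $x \in \cC$ that centralise~$\Sigma$.
\end{itemize}

The unital subalgebra of $A$ generated by $\cC'$ has a quotient $A'$ in which no
non-zero element of $\cC'$ vanishes, and in which every non-zero ideal contains
such an element. From now on all products are taken in~$A'$. As $K$ is not
abelian, there are $b,c \in \cC'$ with $\beta = bc \ne 0$. By
Lemma~\ref{lem:ideal}, applied to $(K,\cC')$, there are
$k_1,\ldots,k_{13} \in \cC'$ that map into $A'\beta A'$ and satisfy
\[
h = [k_1,\ldots,k_{13}] \ne 0 .
\]
Choose a finite set $\Sigma' \subseteq \cC'$, containing $b$, $c$ and the $k_i$,
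such that all $k_i$ lie in $U\beta U$, where $U$ is the unital subalgebra
generated by~$\Sigma'$. Take $\Sigma$ as in~$(\dagger)$. By the Sandwich Theorem
there is a non-zero element
\[
x = [h,s_1,\ldots,s_q] \in \cC', \qquad \text{with $q \ge 0$ and $s_i \in \Sigma$,}
\]
that centralises~$\Sigma$. Thus $x\Sigma' = \Sigma'x = 0$.

Let $y,y' \in K$. Then $[x,y,b] = xyb+byx$. Using $cKc=0$, $bcb=0$ and
$cx=xc=0$, we obtain
\[
0 = b\,c\,[x,y,b,y']\,c = -\beta\, y'xy\, \beta .
\]
For $s \in \Sigma'$ we have $syx = [s,y]x$ and $xys = x[y,s]$. So
$UKx = Kx$ and $xKU = xK$. Let $H$ be the Lie subalgebra generated by the~$k_i$.
It maps into $U \beta U$, and therefore
\begin{equation}\label{equ:two-sided}
Hx = xH = 0 \qquad \text{and} \qquad H\,K\,x\,K\,H = 0 .
\end{equation}

Apply the mirror image of~\eqref{equ:filtration} to the elements of $xKH$. As $h$
is a commutator of length $13$ in $H$, we get $hK^{\le 3}xKH=0$. So every
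$\tau \in hK^{\le 3}x$ satisfies $H \subseteq K_1(\tau)$ and
$h \in K_{13}(\tau)$. Let $Z$ be the set of all $[h,Y,x]$, where $Y$ is a triple
in~$K$. Then $Z \subseteq K_9(\tau)$. By \eqref{equ:filtration} and by symmetry,
\[
hK^{\le 3}x\, K^{\le 9} Z = 0 \qquad \text{and} \qquad
Z K^{\le 9}\, xK^{\le 3}h = 0 .
\]
Each word in the expansion of an element of $Z$ ends in an element of
$hK^{\le 3}x$ or begins with an element of $xK^{\le 3}h$. Hence
$Z K^{\le 9} Z K^{\le 9} Z = 0$. It follows that, for all triples
$Y_1,\ldots,Y_7$ in~$K$,
\[
\Phi(h,x) = \big[\, [z_1,Y_5,z_2],\, Y_7,\, [z_3,Y_6,z_4] \,\big],
\qquad \text{where $z_i = [h,Y_i,x]$,}
\]
vanishes in~$A'$. If the triples are taken from $\cC'$, then $\Phi(h,x)$ lies in
$\cC'$ and so is zero in~$L$. By multilinearity it is zero in $L$ for all triples
in~$K$.

Now apply Lemma~\ref{lem:closure} to $s_1,\ldots,s_q$ in turn. It shows that
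$\Phi(x,x)=0$ for all triples in~$K$. But $(K,\cC')$ is thin, so for each non-zero
$u \in \cC'$ there is a triple $Y$ in $\cC'$ with $[u,Y,u] \ne 0$. Using this three
times, starting from $x$, we find a non-zero value of $\Phi(x,x)$. This is a
contradiction.
\end{proof}

\subsection{Uniformity in the characteristic}

Let $\mathsf S$ be the Lie algebra over the prime field with generators
$s_1,s_2,\ldots$, subject only to the condition that these are sandwiches. All
Lie monomials in the $s_i$ are sandwiches. Put $\cT_0 = \varnothing$. For
$i \ge 1$, let $\cT_i$ be the set of Lie monomials $h$ such that
\begin{equation}\label{equ:T}
[s,h,s',s'',h] \in \operatorname{span} \cT_{i-1},
\end{equation}
where $s,s',s''$ are distinct generators that do not occur in~$h$.

\begin{Cor}\label{cor:uniform}
There is an absolute constant $T_0$ such that
$s_1 \in \operatorname{span}\cT_{T_0}$, in characteristic $0$ and in every
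characteristic $p>5$.
\end{Cor}

\begin{proof}
Any substitution of Lie monomials for the generators defines an endomorphism
of~$\mathsf S$. Induction on $i$ now gives three facts. The set $\cT_i$ is stable
under such substitutions. It consists of the monomials that are thick modulo
$\operatorname{span}\cT_{i-1}$. By Lemma~\ref{lem:closure} it spans an ideal,
which contains $\cT_{i-1}$.

If a monomial is thick modulo the union of these ideals, then it
satisfies~\eqref{equ:T} for some~$i$. So the monomials form a thin sandwich
system in the quotient, which is zero by Proposition~\ref{prop:thick}. Hence in
each characteristic $s_1 \in \operatorname{span}\cT_i$ for some~$i$.

Over $\Q$, a relation~\eqref{equ:T} involves only finitely many elements of
$\cT_{i-1}$, finitely many consequences of the defining relations and finitely
many denominators. By induction, a monomial that lies in $\cT_i$ over $\Q$ does
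so over $\F_p$ for almost all~$p$. So the value of $i$ found over $\Q$ works for
almost all primes. We enlarge it to cover the remaining ones.
\end{proof}

\section{Engel Lie algebras and the nilpotency class}\label{sec:class}

In this section we prove Theorem~\ref{thm:Lie}. The Engel identity is equivalent
to its linearisation, so we may extend scalars. Thus we assume that the field is
infinite and that $L$ is the free $n$-Engel Lie algebra on $d$ generators. Both
$L$ and $A = \Ad(L)$ are graded, with the generators in degree~$1$. The
\emph{degree} of an element is the largest degree of a non-zero homogeneous
component.

\subsection{A verbal series}

For a set $\cF$ of multihomogeneous Lie polynomials, let $\cF(L)$ be the span of
their values in~$L$. As the field is infinite, $\cF(L)$ contains the values of all
partial linearisations. So it is a graded ideal.

\begin{Defi}
A \emph{Baer series} of length $T$ is a chain
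$0 = L_0 \subseteq \ldots \subseteq L_T = L$ with $L_j = \cF_j(L)$, such that every
value of a polynomial in $\cF_j$ is \emph{$j$-special}. By this we mean that its
image generates an abelian ideal of $L_j/L_{j-1}$.
\end{Defi}

We need three standard facts, valid in any Lie algebra over our field.
\begin{enumerate}[\rm (a)]
\item If $a^m=0$ in the adjoint representation, where $4 \le m \le n$, then the
  commutator $[y,a,\ldots,a]$ with $m-1$ entries $a$ has $(m-1)$st power zero,
  for every~$y$. This is Kostrikin's descent lemma; see
  \cite[Ch.~2]{Ko90} or \cite[\S 1]{Be77}.
\item If $b^3=0$, then $[y,b,b]^2 = b^2y^2b^2$ for all $y$; see~\cite[\S 1]{Be77}.
\item If $b^3=0$, then $x \bullet y = \frac12[x,b,y]$ induces a Jordan algebra
  structure on the quotient by the kernel of $b^2$. Its $U$-operators are given
  by $U_y(x) = \frac14[x,b,b,y,y]$; see~\cite{FGG07}.
\end{enumerate}

The first half of the next proof is Kostrikin's descent to sandwiches, in Jordan
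language.

\begin{Prop}\label{prop:series}
The Lie algebra $L$ has a Baer series of length $T \le T_0\, 2^n (n+1)^2$.
\end{Prop}

\begin{proof}
A \emph{sandwich step} passes from an ideal $J = \cF(L)$ to $J+f(L)$, where $f$ is
a multihomogeneous polynomial whose values are sandwiches in $L/J$. Let
$3 \le m \le n$ and suppose that all values of $f$ have $m$th power zero on $L/J$.
We claim that $J+f(L)$ is reached from $J$ in at most $2^{m-3}(n+1)$ sandwich
steps.

For $m \ge 4$ put $f' = [y,f,\ldots,f]$, with $m-1$ entries~$f$ and a new
variable~$y$. By~(a), the induction hypothesis applies first to $f'$ and $J$, and
then to $f$ and $J+f'(L)$.

For $m=3$ let $y^{\bullet j}$ be the polynomial that gives the $j$th Jordan power
of $y$ at $f$, and put $f_j = [y^{\bullet j},f,f]$. Jordan multiplication by $y$ is
a multiple of $\mathrm{ad}[y,f]$, so $f_{n+1}(L)=0$. Let $j \ge 2$ and work modulo
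$J+f_j(L)$. Then the Jordan algebra at any value of $f$ satisfies
$y^{\bullet j}=0$. Let $\lambda(x,y)$ be the linearisation of $y^{\bullet j}$ that
is linear in~$x$. In terms of Jordan triple products,
\[
\lambda(x,y) \bullet y^{\bullet (j-1)} = U_{y^{\bullet(j-1)}}(x) +
\sum_{i=0}^{j-2} \{ y^{\bullet i},\, x,\, y^{\bullet (2j-2-i)} \}.
\]
This is immediate in special Jordan algebras, and it holds in general because
two-generator Jordan algebras are special, by Shirshov's theorem~\cite{ZSSS82}.
Hence $U_{y^{\bullet(j-1)}}=0$, and the values of $f_{j-1}$ are sandwiches by (b)
and~(c). Modulo $J+f_1(L)$ the values of $f$ are sandwiches. So the polynomials
$f_n,\ldots,f_1,f$ give $n+1$ steps, and the claim is proved.

Taking for $f$ a single variable, we get from $0$ to $L$ in at most $2^n(n+1)$
sandwich steps. It remains to refine one such step $J \subseteq I = J+f(L)$ into
$T_0(n+1)$ steps of a Baer series.

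Let $\mathcal G_i$ be the set of polynomials obtained from the monomials in
$\cT_i$ by substituting, for the generators, copies of $f$ in disjoint variables.
Put $J_i = J+\mathcal G_i(L)$. Then $J_0=J$, and $J_{T_0}=I$ by
Corollary~\ref{cor:uniform}. Since the values of $f$ span $I/J$,
relation~\eqref{equ:T} shows that the values of $\mathcal G_i$ are thick in
$I/J_{i-1}$.

We refine $J_i/J_{i-1}$ by the first $n$ proper terms of its derived series. The
$k$th term is spanned by the values of the $k$-fold iterated commutators of
polynomials from $\mathcal G_i$, in disjoint variables. By Lemma~\ref{lem:thick}
these values are $(4+k)$-thick in $I/J_{i-1}$. For $k=n$ they generate abelian
ideals, by Lemma~\ref{lem:basic}(1). The other $n$ factors are abelian.
\end{proof}

\subsection{Descent along the series}

Fix a Baer series as in Proposition~\ref{prop:series}. Lie monomials in
$j$-special elements are $j$-special, and they lie in $L_{j-1}$ if one of the
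elements occurs twice. With the constants~\eqref{equ:constants}, put
\[
g_j = \big(nS\,(nM)^Q\big)^j, \qquad \Delta_T = g_T, \qquad
\Delta_{j-1} = S\Delta_j^{\,2}.
\]
For $0 \le j \le T$, let $I_j$ be the ideal of $A$ generated by all products of
$g_j$ elements of $L_j$ whose degrees add up to at most~$\Delta_j$.

\begin{Lem}\label{lem:descent}
Let $1 \le j \le T$ and $N_j = S\, d^{\Delta_j^2+1}$. Then
$I_j^{\,N_j} \subseteq I_{j-1}$.
\end{Lem}

\begin{proof}
First, a homogeneous element of $L_j$ of degree $\delta$ is a combination of
$j$-special elements of degree at most~$\delta^2$. Indeed, let $f \in \cF_j$. The
component of degree $\delta$ of a value of $f$ is zero unless
$\deg f \le \delta$, and it does not change if we truncate the arguments at
degree~$\delta$. By interpolation along the grading automorphisms, it is a
combination of values of $f$ at arguments of degree at most~$\delta$. So $I_j$ lies
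in the ideal generated by the products of $g_j$ special elements of total degree
at most~$\Delta_j^2$.

Put $g = nSg_{j-1}$, so that $g_j = (nM)^Qg$. Let $B_k$ be the span of the values
of $w^{(k)}$ at Lie monomials in the factors of such a product. Then $B_{k+1}$ is
the $M$th term of the lower central series of $B_k$, and so it is an ideal
of~$B_0$. By Lemma~\ref{lem:basic}(1), a product of $nM$ elements of $B_k$ is a
combination of regroupings with a factor in $B_{k+1}$. Such factors can be moved
to the left. After $Q$ rounds we see that $I_j$ lies in the ideal generated by the
products
\[
\pi = w_1 \cdots w_g,
\]
where each $w_i$ is a value of $w$ at $j$-special elements, and the degrees of all
these elements add up to at most~$\Delta_j^2$.

The products $\pi$ span a space of dimension at most $d^{\Delta_j^2+1}$. Choose a
basis among them. By the pigeonhole principle it suffices to show that
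\[
\pi\, h_1\, \pi\, h_2 \cdots h_{S-1}\, \pi \in I_{j-1}
\qquad \text{for all $h_i \in A$.}
\]
By Lemma~\ref{lem:basic}(1) we may assume that each $h_i$ is a product of fewer
than $n$ elements of~$L$. We call these elements separators. There are fewer than
$nS$ of them.

Apply Proposition~\ref{prop:rewrite} to the $S$ copies of $w_1$, treating each
other factor as the image of a separate generator~$y_i$. The free Engel pair is
multigraded. So we get a combination of products in which each of the other
factors still occurs exactly once, intact. The arguments of the copies of $w_1$
are redistributed, and some of them form a repeat, whose value lies in~$L_{j-1}$.
Do the same for $w_2,\ldots,w_g$ in turn, keeping the repeats already produced
intact.

Each final term is a product of the separators and of elements of $L_j$. The
latter have total degree at most $S\Delta_j^2 = \Delta_{j-1}$, and $g$ of them lie
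in~$L_{j-1}$. Some run of factors without separators contains at least
$g/(nS) = g_{j-1}$ of these. As $L_{j-1}$ is an ideal, we can move them to the
front of the run. Hence the term lies in~$I_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
The ideal $I_T$ contains all products of $g_T$ generators, and $I_0=0$. By
Lemma~\ref{lem:descent}, all products of $g_TN_1 \cdots N_T$ generators vanish
in~$A$. Put $\Delta = (Sg_T)^{2^T}$. From $S\Delta_{j-1} = (S\Delta_j)^2$ we get
$(S\Delta_j)^2 \le \Delta$, and hence $N_j \le d^\Delta$, for $1 \le j \le T$. So $L$
is nilpotent of class at most $d^{(T+1)\Delta}$.

Write $e_k$ for any quantity that is bounded by $\exp_k(O(n^3))$, with an absolute
implied constant. By \eqref{equ:constants} and Proposition~\ref{prop:series},
\[
N,\, T = e_1, \qquad M,\, \Lambda = e_2, \qquad S = e_3, \qquad Q = e_4 .
\]
Therefore $\log_2 \Delta = e_4$ and $(T+1)\Delta = e_5$, as required.
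\end{proof}

\section{Burnside numbers and the iterated $p$-power series}\label{sec:groups}

In this section we return to groups and prove the two remaining statements.

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $k$ be the class of $R(d,p)$. The lower central series gives a $d$-generator
Lie algebra over $\F_p$ with the same class and the same order as the group. By a
classical theorem of Magnus and Sanov it is $(p-1)$-Engel; see~\cite{Ko90,VL93}.
So $k \le d^{E(p)}$ for $p \ge 7$, by Theorem~\ref{thm:Lie}. For $p \le 5$ we have
$k \le 6d$, as recalled in Section~\ref{sec:intro}. The Lie algebra has dimension
at most $d^{k+1}$. After enlarging the constant $c$, we obtain
$\lvert R(d,p) \rvert \le \exp_2(d^{E(p)})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iterated}]
Let $m_i$ be the index and $d_i$ the rank of $\Pi_i^*(F)$. By the Schreier formula,
\[
d_i - 1 = (d-1)\,m_i \qquad \text{and} \qquad m_{i+1} = m_i\, \lvert R(d_i,p) \rvert .
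\]
Write $E = E(p)$. Theorem~\ref{thm:groups} gives $d_{i+1} \le \exp_2(d_i^E)^2$, and
hence $d_{i+1}^{2E} \le \exp_2(d_i^{2E})$. This proves the upper bound.

For $p \ge 5$, the finite groups of exponent $p$ have unbounded class, by
Razmyslov's theorem~\cite{Ra71}. So a commutator of $k$ distinct free generators of
$R(d,p)$ does not lie in the $(k+1)$st term of the lower central series. Choose one
such commutator for each non-empty set of generators. By sending generators to $1$
we see that their images in the associated Lie algebra are linearly independent.
Hence $\lvert R(d,p) \rvert \ge p^{2^d-1} \ge \exp_2(d)$. It follows that
$d_{i+1} > m_{i+1} \ge \exp_2(d_i)$, which gives the lower bound.
\end{proof}

The height $8$ in Theorem~\ref{thm:groups} comes from wasteful choices
in~\eqref{equ:constants}, and we do not expect it to be optimal. For exponent $p^i$
the obstacle is more serious, because Lemma~\ref{lem:basic}(1) fails when $n \ge p$.
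This leaves two natural problems.

\begin{Qu}
Is the nilpotency class of $R(2,p)$ at most $2^{p^{O(1)}}$?
\end{Qu}

\begin{Qu}
Is $\lvert R(d,p^i) \rvert$ bounded by a tower of exponentials in $d$ and $p$ of
height $O(i)$, as is the case for $\lvert F : \Pi_i^*(F) \rvert$?
\end{Qu}

\end{document}
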